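\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.2in]{geometry}
\newcommand{\eps}{\varepsilon}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\av}[1]{\langle #1\rangle}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{The phase transition for synchronisation by noise\\ of the stochastic quantisation equation in dimensions $2$ and $3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

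\begin{document}
\maketitle

\begin{abstract}
We determine the masses $\mu$ for which the stochastic quantisation equation on $\RR^3$ synchronises. Let $\mu_c$ be the mass at which the susceptibility diverges. Synchronisation, uniformly in the initial condition, holds if and only if $\mu\ge\mu_c$. It is exponentially fast if and only if $\mu>\mu_c$, and then the rate is explicit and uniform in the volume. For $\mu<\mu_c$ there are two ergodic invariant measures with opposite magnetisation. On $\RR^2$ we obtain the same picture for all $\mu\ne\mu_c$. In particular, the phase transition of the continuum $\Phi^4$ model is sharp in both dimensions and continuous in dimension three.

\medskip\noindent\textbf{MSC 2020}: 60H17, 37A25, 81T08, 82B27.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this work is synchronisation by noise in large and infinite volume for
\begin{equation}\label{eq:spde}
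\begin{cases}
(\partial_t-\Delta)u=-\lambda(u^3-3\infty u)-\mu u+\sqrt2\,\xi & \text{on }(0,\infty)\times\mathbb T^d_L,\\
u|_{t=0}=f.
\end{cases}
\end{equation}
Here $d\in\{2,3\}$, $\lambda>0$, $\mu\in\RR$, and $\xi$ is space-time white noise. The torus $\mathbb T^d_L$ has side $L\in\{2,4,8,\dots\}$, and $\mathbb T^d_\infty=\RR^d$. We write $u_L(t;f)$ for the solution and measure synchronisation by
\[
\D_L(t):=\sup_{f_1,f_2\in\X_L}\|u_L(t;f_1)-u_L(t;f_2)\|,
\]
where $(\X_L,\|\cdot\|)$ is a weighted H\"older space of exponent $-\frac{d-2}2-\kappa$ (see Section \ref{s:notation}).

For $L<\infty$ let $\chi_L(\mu)$ be the variance of $L^{-d/2}\int_{\mathbb T_L^d}\phi$ under the invariant measure $\nu_L$. Set
\[
\mu_c:=\inf\{\mu:\sup_L\chi_L(\mu)<\infty\},\qquad
\gamma_L(\mu):=\exp\Big(-\int_0^\infty\Big(\chi_L(\mu+s)-\frac1{1+s}\Big)\dd s\Big),
\]
and $\gamma_\infty:=\limsup_{L\to\infty}\gamma_L$. The critical mass $\mu_c$ is finite \cite{GJS75,FSS76,CGW22,BD24}. Our main result is the following.

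\begin{theorem}\label{thm:main}
Let $p>2d/\kappa$. The following bounds hold for $t\ge2$, with constants independent of $t$ and $L$.
\begin{enumerate}[(i)]
\item For every $\mu\in\RR$, $\theta\in(0,1)$ and $L\le\infty$,
\[
\E\,\D_L(t)^p\lesssim\ee^{-\theta\gamma_L(\mu)t}.
\]
The rate $\gamma_L(\mu)$ is positive for $L<\infty$. If $\mu>\mu_c$, then $\inf_{L\le\infty}\gamma_L(\mu)>0$.
\item If $\mu=\mu_c$, then $\E\,\D_\infty(t)\gtrsim t^{-1/2}$. If in addition $d=3$, then
\[
\E\,\D_\infty(t)^p\lesssim(\log t)^{-1/243}\qquad\text{and}\qquad\lim_{t\to\infty}\sup_{L\le\infty}\E\,\D_L(t)^p=0.
\]
\item If $\mu<\mu_c$, then $\E\,\D_\infty(t)\ge2m_*$, where $m_*:=\sqrt{2(\mu_c-\mu)/(3\lambda)}$.
\end{enumerate}
\end{theorem}

Gess and Tsatsoulis \cite[Theorem 1.1]{GT20} proved $\E\,\D_L(t)^p\lesssim\ee^{-\lambda_*t}$ on a fixed torus, with no control on the dependence of $\lambda_*$ or of the prefactor on the volume. Up to scaling, their statement is the case $L<\infty$ of (i), which in addition supplies a rate. Parts (ii) and (iii) show that $\mu>\mu_c$ is exactly the range in which such a bound holds uniformly in the volume. For the invariant measures we obtain the following consequence.

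\begin{corollary}\label{cor:main}
Let $L=\infty$. If $\mu>\mu_c$, or if $d=3$ and $\mu=\mu_c$, then \eqref{eq:spde} has a unique invariant measure. It is the law of a stationary solution $\eta$ with $\sup_f\|u_\infty(t;f)-\eta(t)\|\le\D_\infty(t)$. If $\mu<\mu_c$, there are two translation invariant, ergodic invariant measures with means $\pm m$, where $m\ge m_*$.
\end{corollary}

Two questions are left open. For $d=2$ and $\mu=\mu_c$ we only prove that synchronisation is equivalent to the vanishing of the spontaneous magnetisation (Remark \ref{rem:d2}). For $d=3$ and $\mu=\mu_c$ our upper and lower bounds do not match, and we do not expect the logarithm to be optimal.

The proof has three ingredients. After reducing the problem to the mean of the maximal solution, we first show that adding a constant external field $h$ moves the lattice $\Phi^4$ measure upwards by at most $h/\gamma_L$, \emph{pointwise}. This gives (i) with no entropy bound and no estimate on the speed of propagation. Second, we observe that the inequality of Aizenman, Barsky and Fern\'andez \cite{ABF87}, applied to the Ising approximation of \cite{SG73}, yields an inequality whose constants do not depend on the mesh. This gives the lower bounds. Third, for $d=3$ we prove a power-law bound on the critical magnetisation in an external field, again uniformly in the mesh (Theorem \ref{thm:static}). The idea is that a non-zero magnetisation kills the random walks of \cite{BFS82} faster than their total weight can grow.

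Let us describe the related literature. Synchronisation for order-preserving systems was developed in \cite{FGS17,BS20,GT20}. Controlling a monotone dynamics by the mean of its maximal solution is classical for spin systems, see for example \cite{MO94}. On $\RR^3$, exponential synchronisation was proved for small coupling by Duch, Hairer, Yi and Zhao \cite{DHYZ25}. See also \cite{DG26} for a fractional model.

The closest results are those of Bauerschmidt, Dagallier and Weber \cite{BDW25} for $d=2$ and of Peroni and Weber \cite{PW26} for $d=3$. Using the log-Sobolev inequality of \cite{BD24}, they prove uniqueness of the invariant measure and exponential convergence in law above the critical mass. Thus uniqueness for $\mu>\mu_c$ is due to them. (The critical mass of \cite{PW26} involves a supremum over small meshes and is at least our $\mu_c$.) Neither paper treats $\mu\le\mu_c$. The existence of two phases for all $\mu<\mu_c$ is stated as an expectation in \cite{BDW25}, and \cite{PW26} leave open whether their threshold is the critical point of the continuum theory.

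On a fixed lattice, sharpness is due to \cite{ABF87}. Continuity for $d\ge3$ is due to \cite{ADS15} for the Ising model and to \cite{GPPS22} for the $\varphi^4$ model. A power-law bound on the critical magnetisation of the nearest-neighbour Ising model on $\ZZ^3$ was recently deduced from a one-arm estimate in \cite{OneArm}. What is needed here is uniformity in the mesh. Our first ingredient combines the inequality of Ding, Song and Sun \cite{DSS23}, used as in \cite{BD24}, with stochastic localisation \cite{Eld13,EM22}, viewed as a transport map as in \cite{MS24}. The comparison of energies with and without field in our third ingredient goes back to Lebowitz \cite{Leb77}.

Finally we specify the renormalisation. For $L<\infty$, the solution $u_L$ is the limit, along dyadic $\eps\to0$, of the dynamics
\begin{equation}\label{eq:lattice}
\dd u=(\Delta^\eps u-\lambda u^3-\mu_\eps u)\,\dd t+\sqrt2\,\dd B,\qquad \mu_\eps:=\mu-3\lambda C_\eps,
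\end{equation}
on $\Lambda=\eps\ZZ^d/L\ZZ^d$. Here $B$ is a standard Brownian motion in $L^2(\Lambda)$. As in \cite{BDW25,PW26}, the counterterm $C_\eps$ is that of the infinite lattice, so it depends on neither $L$ nor $\mu$. The solution $u_\infty$ is the limit of $u_L$ constructed in \cite{MW17,DHYZ25}.

\subsection{Notation and basic definitions}\label{s:notation}

Fix $\kappa>0$ small (for $d=3$ one may take $\kappa=10^{-4}$, as in \cite{DHYZ25}) and let $\alpha_0=\frac{d-2}2+\kappa$. With $f_s=\ee^{s\Delta}f$ and $\mathrm w(x)=(1+|x|^2)^{-\kappa/2}$, set
\[
\|f\|:=\sup_{s\in(0,1]}s^{\alpha_0/2}\|\mathrm wf_s\|_\infty .
\]
Let $\X_\infty$ be the closure of $C_c^\infty(\RR^d)$ in this norm, and $\X_L\subset\X_\infty$ the closure of the smooth $L$-periodic functions. On $\X_L$, $L<\infty$, the norm is equivalent to the unweighted one. We write $\|\cdot\|_*$ for the norm with $\kappa/2$ in place of $\kappa$, in both $\alpha_0$ and $\mathrm w$. Its bounded sets are relatively compact in $\X_\infty$. Averaging Jensen's inequality $|f_s|^p\le\ee^{(s-s')\Delta}|f_{s'}|^p$ over $s'\in[s/4,s/2]$ gives
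\begin{equation}\label{eq:embed}
\|f\|^p\lesssim\int_0^1s^{(\alpha_0p-d)/2}\,\|\mathrm wf_s\|_p^p\,\frac{\dd s}s .
\end{equation}
We write $f\preceq g$ if $g-f$ is a non-negative distribution. A \emph{white noise semi-flow} is a family of random maps $u(t;s;\cdot)$, $s\le t$, such that $u(t;r;\cdot)=u(t;s;u(s;r;\cdot))$, the maps over disjoint time intervals are independent, and their law is invariant under time shifts. We omit $s$ when $s=0$.

On the lattice, $\int$ means $\eps^d\sum_{x\in\Lambda}$. Norms, kernels, convolutions and Fourier transforms refer to this measure, and $\hat p^2$ is the symbol of $-\Delta^\eps$. We write $\av{F;F'}$ for a covariance. The constants $c,C$ never depend on $\eps$ or $L$.

\section{General framework}

Let $u_L$, $L\in\{2,4,\dots,\infty\}$, be white noise semi-flows on $\X_L$ with the following properties.

\begin{assumption}\label{ass:1}
The maps $u_L(t;s;\cdot)$ are continuous and preserve $\preceq$.
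\end{assumption}
\begin{assumption}\label{ass:2}
Their law is invariant under conjugation by translations and by $f\mapsto-f$.
\end{assumption}
\begin{assumption}\label{ass:3}
For every $q<\infty$, $\sup_{L\le\infty}\E\sup_f\|u_L(1;f)\|_*^q<\infty$.
\end{assumption}
\begin{assumption}\label{ass:4}
If $L_n\to\infty$, $f_n\in\X_{L_n}$ and $f_n\to f$ in $\X_\infty$, then $u_{L_n}(t;f_n)\to u_\infty(t;f)$ in law for $t\ge1$.
\end{assumption}

By the flow property, the bound in Assumption \ref{ass:3} holds uniformly at all times $t\ge1$. For such $t$ define
\[
m_L(t):=\sup_{f\in\X_L}\E\big[(\ee^{\Delta}u_L(t;f))(0)\big].
\]

\begin{theorem}\label{thm:frame}
Under Assumptions \ref{ass:1}--\ref{ass:4}, $m_L$ is non-negative, non-increasing and bounded uniformly in $L$. For $L<\infty$ it equals $\sup_f\E L^{-d}\int_{\mathbb T_L^d}u_L(t;f)$. Moreover:
\begin{enumerate}[(a)]
\item For $p>2d/\kappa$ and $\theta\in(0,1)$, uniformly in $L$ and $t\ge1$,
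\[
2m_L(t)\le\E\,\D_L(t),\qquad\E\,\D_L(t)^p\lesssim m_L(t)^\theta .
\]
\item $\limsup_{L\to\infty}m_L(t+1)\le m_\infty(t)\le\liminf_{L\to\infty}m_L(t)$.
\item For $L=\infty$ there are stationary solutions $\eta_-\preceq\eta_+$ whose laws are translation invariant, ergodic invariant measures with means $\pm\lim_{t\to\infty}m_\infty(t)$. If this limit is zero, the invariant measure is unique.
\end{enumerate}
\end{theorem}

\begin{proof}
We omit the index $L$ except in Step 3.

\emph{Step 1}: We construct extremal solutions as in \cite{GT20}. For $t\ge s+1$, the family $u(t;s;R)$ is increasing in the constant $R$ and almost surely bounded in $\|\cdot\|_*$. Hence it converges to limits $u_\pm(t;s)$ as $R\to\pm\infty$. Since bounded functions are dense,
\[
u_-(t;s)\preceq u(t;s;f)\preceq u_+(t;s)\qquad\text{for all }f .
\]
By Assumption \ref{ass:2}, the pair $(u_-,u_+)$ is stationary in space and $u_-$ has the law of $-u_+$. The mean of $u_+(t)$ is therefore a non-negative constant. This constant equals $m_L(t)$, and it also equals the second supremum in the statement. Monotonicity in $t$ follows from the flow property, and boundedness from Assumption \ref{ass:3}.

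\emph{Step 2}: Let $v=u_+(t)-u_-(t)\succeq0$. Then $\D(t)=\|v\|$ and $\E v_s(x)=2m(t)$, which gives the first bound in (a). By stationarity and Assumption \ref{ass:3}, $\E v_s(x)^q\lesssim s^{-(\alpha_0-\kappa/2)q/2}$ for every $q$. With $q=(p-\theta)/(1-\theta)$, H\"older's inequality gives
\[
\E v_s(x)^p\le(\E v_s(x))^\theta(\E v_s(x)^q)^{1-\theta}\lesssim m(t)^\theta s^{-(\alpha_0-\kappa/2)p/2}.
\]
We insert this in \eqref{eq:embed}. Both integrals converge because $p\kappa>2d$, and (a) follows.

\emph{Step 3}: The second inequality in (b) follows from Assumption \ref{ass:4} with $f_n=f=R$, on letting $R\to\infty$. For the first, let $g_L(f)=\E(\ee^\Delta u_L(t;f))(0)$, so that $m_L(t+1)=\E g_L(u_{L,+}(1))$. The functions $g_L$ are uniformly bounded and the laws of $u_{L,+}(1)$ are tight in $\X_\infty$. By Assumption \ref{ass:4}, $\limsup_L\sup_{K\cap\X_L}g_L\le m_\infty(t)$ for every compact $K$. This proves (b).

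\emph{Step 4}: For $s'\le s-1$ we have $u_+(t;s')\preceq u_+(t;s)$. Applied to the difference, the argument of Step 2 gives
\[
\E\|u_+(t;s)-u_+(t;s')\|^p\lesssim\big(m(t-s)-m(t-s')\big)^\theta .
\]
So $u_+(t;s)$ converges in $L^p$, as $s\to-\infty$, to a limit $\eta_+(t)$. By continuity, $\eta_+(t)=u(t;s;\eta_+(s))$. Its law $\nu_+$ is invariant and translation invariant, and has the stated mean. We define $\eta_-$ in the same way.

Let $\nu$ be invariant and let $f\sim\nu$ be independent of the flow. Then $u_+(0;s)-u(0;s;f)\succeq0$. Hence the mean of $\nu$ is at most that of $\nu_+$. If the means agree, this difference tends to zero in probability as a distribution, and $\nu=\nu_+$. Thus $\nu_+$ is extremal among invariant measures, that is, ergodic. If $m(t)\to0$, every invariant measure has mean zero and so equals $\nu_+$.
\end{proof}

\section{Applications to the stochastic quantisation equation}

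The solutions of \eqref{eq:spde} satisfy Assumptions \ref{ass:1}--\ref{ass:4}. For $d=3$, the continuous solution map on $\X_\infty$, its symmetries and the convergence of the periodic solutions are contained in \cite[Theorem 2.5]{DHYZ25}. The adaptation to our conventions is \cite[Theorem 1.7 and Lemma 1.8]{PW26}. Assumption \ref{ass:3} is the local coming down from infinity estimate of \cite{MoW20}, used as in \cite{DHYZ25}. For $d=2$ these facts are in \cite{MW17} and \cite[Section 2.5]{BDW25}, whose compactness and uniqueness argument applies to any convergent sequence of periodic data. Order preservation is proved in \cite{GT20} for $L<\infty$ and passes to the limit. It remains to estimate $m_L$, which we do on the lattice.

\subsection{Lattice approximation}

For $b:\Lambda\to\RR$ let $\av{\cdot}_\mu^b$ denote the expectation under
\[
\nu_\mu^b(\dd\phi)\propto\exp\Big(-\int\Big[\frac12|\nabla^\eps\phi|^2+\frac\lambda4\phi^4+\frac{\mu_\eps}2\phi^2-b\phi\Big]\Big)\dd\phi .
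\]
We omit $b$ when it is zero. The dynamics \eqref{eq:lattice} is order preserving and reversible for $\nu_\mu$. For constant $h\ge0$ put
\[
S=\int\phi,\qquad G_\mu(x)=\av{\phi_0\phi_x}_\mu,\qquad\chi(\mu)=\int G_\mu,\qquad M(\mu,h)=\av{\phi_0}_\mu^h,
\]
\[
k(\mu)=\exp\int_0^\infty\Big(\chi(\mu+s)-\frac1{1+s}\Big)\dd s,\qquad
\bar k(\mu)=\exp\int_0^\infty\Big|\chi(\mu+s)-\frac1{1+s}\Big|\dd s .
\]
We use the Griffiths, GHS and FKG inequalities \cite{SG73}, and the following three known facts.

\begin{enumerate}[(F1)]
\item For every $b$, of arbitrary sign, $0\le\av{\phi_x;\phi_y}_\mu^b\le G_\mu(x-y)$ (\cite{DSS23} and \cite[Proposition 2.4]{BD24}). Moreover $0\le\hat G_\mu(p)\le\min\{\chi(\mu),1/\hat p^2\}$ by the infrared bound \cite{FSS76}.
\item For fixed $L$ and $\mu$, $\chi(\mu)$ is bounded in $\eps$ \cite[Section 1]{BD24}. For every $\mu$ there are $s_0$ and $\mathsf p\in L^1(s_0,\infty)$, independent of $\eps$ and $L$, such that $|\chi(\mu+s)-\frac1{1+s}|\le\mathsf p(s)$ for $s\ge s_0$ \cite[Proposition 4.1]{BD24}. (The counterterm of \cite{BD24} differs from ours by a bounded amount. This is harmless because $\chi$ is decreasing.)
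\item For fixed $L$, the dynamics \eqref{eq:lattice} converges to $u_L$ when the initial data converge (\cite[Theorem 1.1]{HM18} and \cite{ZZ18}; for $d=2$ the same proofs apply and need only Wick powers). The invariant measure $\nu_L$ of $u_L$ is unique and has full support \cite{TW18,HS22}.
\end{enumerate}

We identify lattice fields with piecewise constant functions, which preserves order. Fix $L$. By (F1) and (F2), the field tested against a smooth function has Gaussian tails uniformly in $\eps$, and the measures $\nu_\mu$ are tight in $\X_L$. By (F3), the finite-dimensional distributions of the stationary lattice dynamics converge to those of the stationary solution of \eqref{eq:spde}. In particular $\chi\to\chi_L$ and $k\to1/\gamma_L$, and $\bar k$ and $M$ converge to limits $\bar k_L$ and $M_L$. The convergence of $M$ is locally uniform in $h$.

\subsection{Relaxation of the magnetisation}

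\begin{lemma}\label{lem:transport}
Let $b\le b'$. There is a coupling of $\phi\sim\nu_\mu^b$ and $\phi'\sim\nu_\mu^{b'}$, measurable in $(b,b')$, such that almost surely
\[
\phi\le\phi',\qquad\|\phi'-\phi\|_2\le\ee\,\bar k(\mu)\,\|(1-\Delta^\eps)^{-1}(b'-b)\|_2 .
\]
If $b'-b=h$ is constant, then also $\phi'-\phi\le k(\mu)h$ everywhere.
\end{lemma}

\begin{proof}
Let $\phi\sim\nu_\mu^b$ and $y_s=b+s\phi+B_s$, with $B$ independent of $\phi$. Given $(y_r)_{r\le s}$, the law of $\phi$ is $\nu_{\mu+s}^{y_s}$. Therefore, as in \cite{EM22}, $y$ is a weak solution of
\[
\dd y_s=\av{\phi}_{\mu+s}^{y_s}\,\dd s+\dd B_s,\qquad y_0=b .
\]
The drift is Lipschitz by (F1). So the equation has a unique strong solution, and for this solution $y_s/s$ converges almost surely to a variable with law $\nu_\mu^b$.

Solve the equation from $b$ and from $b'$ with the same $B$, and call the limits $\phi$ and $\phi'$. The difference $v=y'-y$ satisfies $\dot v=\Sigma_sv$, where $0\le\Sigma_s(x,x')\le G_{\mu+s}(x-x')$ by (F1). Hence $0\le v\le\bar v$, where $\dot{\bar v}=G_{\mu+s}*\bar v$ and $\bar v_0=b'-b$. If $\bar v_0=h$, then
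\[
\frac{\bar v_s}s=\frac hs\exp\int_0^s\chi(\mu+r)\,\dd r\longrightarrow k(\mu)h .
\]
In general, $\bar v_s/s$ is obtained from $b'-b$ by the Fourier multiplier $s^{-1}\exp\int_0^s\hat G_{\mu+r}(p)\,\dd r$. Use $\hat G\le1/\hat p^2$ for $r\le\hat p^2$ and $\hat G\le\chi$ afterwards. The upper limit of the multiplier is then at most $\ee\,k(\mu+\hat p^2)\le\ee\,\bar k(\mu)/(1+\hat p^2)$.
\end{proof}

Call a function $\rho\ge0$ \emph{admissible} if it is increasing, bounded and $C^1$ with bounded gradient. Write $\partial\rho(\phi)=\frac{\dd}{\dd c}\rho(\phi+c)|_{c=0}\ge0$, where $c$ is a constant field. By the lemma, $\av{\rho}_\mu^{b+h}\le\av{\rho(\cdot+k(\mu)h)}_\mu^b$. Differentiating at $h=0$ gives
\begin{equation}\label{eq:cov}
\av{\rho;S}_\mu^b\le k(\mu)\av{\partial\rho}_\mu^b .
\end{equation}

\begin{proposition}\label{prop:relax}
For $L<\infty$, $t>1$ and $s,h>0$,
\begin{align}
m_L(t)&\le m_L(1)\,\ee^{-\gamma_L(\mu)(t-1)},\label{eq:exp}\\
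m_L(t)&\le M_L(\mu,h)+C\,\bar k_L(\mu+1)^2\Big(\frac{1+1/\gamma_L(\mu+s)}{t-1}+\frac sh\Big),\label{eq:crit}\\
m_L(t)&\ge M_L(\mu,h)-2\sqrt{th\,M_L(\mu,h)}.\label{eq:low}
\end{align}
\end{proposition}

\begin{proof}
Write $\av\cdot=\av\cdot_\mu$, and let $P_r$ be the semigroup of \eqref{eq:lattice}.

\emph{Step 1}: Let $\rho_0\ge0$ be bounded, continuous and increasing, with $\av{\rho_0}=1$. For $r>0$ the function $\rho_r=P_r\rho_0$ is admissible. This follows from order preservation and the Bismut--Elworthy--Li formula, since the drift is one-sided Lipschitz. By reversibility, $\rho_r$ is the density at time $r$ of the dynamics started from $\rho_0\nu_\mu$. Let $a(r)=L^{-d}\av{\rho_rS}$, which is non-negative by FKG. Integration by parts gives
\begin{equation}\label{eq:aprime}
a'(r)=-L^{-d}\av{\partial\rho_r}\le0 .
\end{equation}
Since $\av S=0$, \eqref{eq:cov} reads $a\le-k(\mu)a'$. Therefore
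\begin{equation}\label{eq:a1}
a(t)\le a(1)\,\ee^{-(t-1)/k(\mu)} .
\end{equation}

\emph{Step 2}: Consider the Markov kernel $T_s$ which, given $\phi$, sets $y=s\phi+B_s$ and draws a new field from $\nu_{\mu+s}^y$ (the proximal sampler of \cite{LST21}). If $\phi\sim\nu_\mu$, then $\nu_{\mu+s}^y$ is the conditional law of $\phi$ given $y$, so $T_s$ is reversible for $\nu_\mu$. If $\rho$ is admissible, then so is $T_s\rho(\phi)=\E\av{\rho}_{\mu+s}^{s\phi+B_s}$, by FKG and (F1). Conditioning on $y$ and using \eqref{eq:cov},
\[
\av{\rho S}-\av{(T_s\rho)S}=\E\av{\rho;S}_{\mu+s}^y=s^{-1}\av{\partial T_s\rho}\le k(\mu+s)\av{\partial\rho}.
\]
Applying this to $T_1$ and then to $T_s$, we get
\begin{equation}\label{eq:two}
\av{\rho S}\le k(\mu+1)\big(1+k(\mu+s)\big)\av{\partial\rho}+\av{(T_sT_1\rho)S}.
\end{equation}

Suppose $\av\rho=1$. By FKG and Strassen's theorem there is a coupling $\psi\le\psi'$ of $\nu_\mu$ and $\rho\nu_\mu$. Apply Lemma \ref{lem:transport} at mass $\mu+1$ to the fields $\psi+B_1\le\psi'+B_1$. This produces $\phi\sim\nu_\mu$ and $\phi'\sim(T_1\rho)\nu_\mu$ with
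\[
\E\|\phi'-\phi\|_2^2\le C\,\bar k(\mu+1)^2L^d\,n(\rho),\qquad n(\rho):=L^{-d}\av{(1+\rho)\|(1-\Delta^\eps)^{-1}\phi\|_2^2}.
\]
Let $\mathcal H$ be the relative entropy of $(T_sT_1\rho)\nu_\mu$ with respect to $\nu_\mu$. By data processing, $\mathcal H$ is at most the relative entropy of the law of $s\phi'+B_s$ with respect to that of $s\phi+B_s$, where $B_s$ is independent of $(\phi,\phi')$. By joint convexity, $\mathcal H\le\frac s2\E\|\phi'-\phi\|_2^2$. The entropy inequality gives
\[
\av{(T_sT_1\rho)S}\le h^{-1}\big(\mathcal H+\log\av{\ee^{hS}}\big)\le h^{-1}\mathcal H+L^dM(\mu,h).
\]
Now take $\rho=\rho_r$ in \eqref{eq:two}, use \eqref{eq:aprime}, and average over $r\in[1,t]$. Since $a$ is non-negative and non-increasing,
\begin{equation}\label{eq:a2}
a(t)\le M(\mu,h)+\frac{C\,\bar k(\mu+1)^2}{t-1}\Big(\big(1+k(\mu+s)\big)a(1)+\frac sh\int_1^tn(\rho_r)\,\dd r\Big).
\end{equation}

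\emph{Step 3}: We let $\eps\to0$. The function $g(f)=\E L^{-d}\int u_L(t;f)$ is bounded, continuous and increasing on $\X_L$, and its supremum is $m_L(t)$. For $\delta>0$ take $\rho_0$ proportional to $(g-m_L(t)+\delta)_+$. Since $\nu_L$ has full support, the normalisation has a positive limit. Hence $\rho_0$ is bounded uniformly in $\eps$, and
\[
\lim_{\eps\to0}a(t)\ge m_L(t)-\delta,\qquad\lim_{\eps\to0}a(1)\le m_L(1).
\]
Expand $n(\rho_r)$ in Fourier modes. Each term converges. By (F1), (F2) and the bound on $\rho_0$, the terms are dominated by a summable sequence, uniformly in $\eps$ and $r$. For $r\ge1$ it follows that
\[
\lim_{\eps\to0}n(\rho_r)\le2\sup_{f,x}\E\big|(1-\Delta)^{-1}u_L(r;f)(x)\big|^2\le C,
\]
by Assumptions \ref{ass:2} and \ref{ass:3} and the bound $|(1-\Delta)^{-1}f(0)|\lesssim\|f\|$. Letting $\eps\to0$ and then $\delta\to0$ in \eqref{eq:a1} and \eqref{eq:a2} proves \eqref{eq:exp} and \eqref{eq:crit}.

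\emph{Step 4}: Let $S_r$ be the value of $S$ along the stationary lattice dynamics. The martingale part of $S_t-S_0$ is a centred Gaussian $\mathcal M$ of variance $2tL^d$. Let $\mathcal M'$ be the same quantity for the time-reversed process. As in \cite{LZ88}, the drifts cancel and $S_0-S_t=\frac12(\mathcal M'-\mathcal M)$. By Cauchy--Schwarz, $\E\ee^{\beta(S_0-S_t)}\le\ee^{\beta^2tL^d}$ for all $\beta>0$.

Tilt the path measure by $\ee^{hS_0}$, which costs relative entropy at most $hM(\mu,h)L^d$, and write $\E^h$ for the new expectation. The entropy inequality gives
\[
M(\mu,h)-L^{-d}\E^hS_t\le\inf_{\beta>0}\Big(\frac{hM(\mu,h)}\beta+\beta t\Big)=2\sqrt{thM(\mu,h)}.
\]
The limit of $L^{-d}\E^hS_t$ as $\eps\to0$ is at most $m_L(t)$, which proves \eqref{eq:low}.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
(i) By (F2), $\gamma_L(\mu)$ is positive for $L<\infty$ and bounded above uniformly in $L$. If $\mu>\mu_c$, then $\chi_L(\mu+s)\le\sup_L\chi_L(\mu)<\infty$ for $s\ge0$, so (F2) also gives $\inf_L\gamma_L(\mu)>0$. The estimate follows from \eqref{eq:exp} and Theorem \ref{thm:frame}(a),(b).

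\smallskip
\emph{Lower bounds in (ii) and (iii).} Let $v>0$ and $\mu'<\mu_c$. By Proposition \ref{prop:sharp},
\[
M_L(\mu,vg_L)\ge v,\qquad g_L:=\frac1{\chi_L(\mu')}+\Big(\mu-\mu'+\frac32\lambda v^2\Big)_+ .
\]
So \eqref{eq:low} with $h=vg_L$ gives $m_L(t)\ge v(1-2\sqrt{tg_L})$. Along a subsequence, $\chi_L(\mu')\to\infty$. Using Theorem \ref{thm:frame}(b) and then letting $\mu'\nearrow\mu_c$, we obtain
\[
m_\infty(t)\ge v\Big(1-2\sqrt{(t+1)\big(\mu-\mu_c+\tfrac32\lambda v^2\big)_+}\Big).
\]
For $\mu<\mu_c$ choose $v=m_*$, which gives $m_\infty(t)\ge m_*$. For $\mu=\mu_c$ choose $v=(24\lambda(t+1))^{-1/2}$, which gives $m_\infty(t)\ge v/2$. Now apply Theorem \ref{thm:frame}(a).

\smallskip
\emph{Upper bound in (ii).} Let $d=3$. For every $\mu>\mu_c$ the hypothesis $\chi(\mu)\le L^2$ of Theorem \ref{thm:static} holds when $L$ is large and $\eps$ is small (depending on $L$). The first bound of that theorem, applied at $\mu_c+s/2$, and (F2) give
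\[
\limsup_{L\to\infty}\frac1{\gamma_L(\mu_c+s)}\le\ee^{C/s},\qquad s\in(0,1].
\]
Let $H(\mu,\cdot)$ be the inverse function of $M(\mu,\cdot)$. Apply the second bound at $\mu_c+s'$ and use Proposition \ref{prop:sharp}. For $v\le v_0$, large $L$ and small $\eps$, we get $H(\mu_c,v)\ge cv^{241}-s'v$. Choosing $s'=\frac c2v^{240}$ shows that
\begin{equation}\label{eq:Mc}
\limsup_{L\to\infty}M_L(\mu_c,h)\le Ch^{1/241}\qquad\text{for small }h>0.
\end{equation}
Finally, $\bar k_L(\mu_c+1)$ is bounded in $L$ by (F2). Thus \eqref{eq:crit} yields
\[
m_\infty(t)\le\limsup_{L\to\infty}m_L(t)\lesssim h^{1/241}+\frac{\ee^{C/s}}t+\frac sh .
\]
For large $t$ take $s=2C/\log t$ and $h=s^{241/242}$. The right-hand side is then of order $(\log t)^{-1/242}$, and Theorem \ref{thm:frame}(a) with $\theta=242/243$ gives the stated rate.

For the last claim fix $\delta>0$. We have just seen that there are $t_0$ and $L_0$ with $m_L(t_0)\le\delta$ for all $L\ge L_0$. Each $m_L$ is non-increasing, and the finitely many remaining ones tend to zero by \eqref{eq:exp}.
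\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The preceding proof shows that $m_\infty(t)\to0$ in the first case and that $m_\infty(t)\ge m_*$ in the second. Apply Theorem \ref{thm:frame}(c). In the first case $\eta:=\eta_+$ satisfies $\eta(t)=u_\infty(t;\eta(0))$, which gives the bound by $\D_\infty(t)$.
\end{proof}

\begin{remark}\label{rem:d2}
Let $\mu=\mu_c$ and $d\in\{2,3\}$. Let $L\to\infty$ in \eqref{eq:crit} and \eqref{eq:low}. In the first, send $t\to\infty$, $s\to0$ and $h\to0$, in this order. In the second, send $h\to0$. This gives
\[
\lim_{t\to\infty}m_\infty(t)=\lim_{h\searrow0}\limsup_{L\to\infty}M_L(\mu_c,h).
\]
So synchronisation at $\mu_c$ is equivalent to the vanishing of the spontaneous magnetisation. For $d=3$ this vanishing is \eqref{eq:Mc}. For $d=2$ we do not prove it.
\end{remark}

\appendix

\section{Inequalities from the Ising approximation}

In the appendices $\eps$ and $L$ are fixed. For a potential $V:\Lambda\to[0,\infty)$ and a constant $h\ge0$, let $\av\cdot_{V,h}$ be the lattice measure with mass $\mu+V(x)$ and field $h$. Write
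\[
M^V(x)=\av{\phi_x}_{V,h},\qquad M=M^0(x),\qquad G=G_\mu,\qquad D(x)=\av{\phi_0\phi_x}_{0,h}-G(x).
\]
By Griffiths' inequalities, $M^V$ decreases in $V$, and $D(x)\ge M^2-G(x)$.

We recall the construction of \cite{SG73}. Place $N$ Ising spins $\sigma_i$ at each site $x$, and let $\phi_x$ be $\omega$ times their sum, where
\begin{equation}\label{eq:omega}
\eps^d\omega^4N^3=\frac1{3\lambda}.
\end{equation}
Give a configuration the weight $\ee^{\mathcal E}$, where
\[
\mathcal E=\frac1{2N\omega^2}\sum_x\phi_x^2-\int\Big[\frac12|\nabla^\eps\phi|^2+\frac{\mu_\eps+V}2\phi^2-h\phi\Big].
\]
For large $N$ this is a ferromagnetic Ising model. As $N\to\infty$, the law of $\phi$ and all its moments converge to those of $\av\cdot_{V,h}$, locally uniformly in $V$.

Suppose that $n_x=O(\sqrt N)$ spins are deleted at each site, all other couplings being kept. Since $\frac1N=\frac1{N-n_x}-\frac{n_x}{N(N-n_x)}$, this is asymptotically the same as adding the potential
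\begin{equation}\label{eq:delete}
W(x)=\frac{n_x}{\eps^d(\omega N)^2}.
\end{equation}

\begin{proposition}\label{prop:sharp}
Let $H(\mu,\cdot)$ be the inverse of the increasing bijection $M(\mu,\cdot)$ of $[0,\infty)$. For all $\mu,\mu'\in\RR$ and $v>0$,
\[
0\le\partial_\mu H(\mu,v)\le v,\qquad\frac{H(\mu,v)}v\le\frac1{\chi(\mu')}+\Big(\mu-\mu'+\frac32\lambda v^2\Big)_+ .
\]
\end{proposition}

\begin{proof}
We have $-\partial_\mu M=\frac12\int\av{\phi_0;\phi_x^2}_{0,h}$. By the Griffiths and GHS inequalities this lies in $[0,M\partial_hM]$, which is the first claim.

Consider a translation invariant ferromagnetic Ising model on a finite torus, with weight $\ee^{\beta\mathcal E}$, constant field $b\ge0$ and magnetisation $\mathsf m$. The inequality of \cite{ABF87} states that, at $\beta=1$,
\[
\mathsf m\le b\,\partial_b\mathsf m+\mathsf m^3+\mathsf m^2\,\partial_\beta\mathsf m .
\]
Take $N=n^d$ with $n$ odd. Since $L/\eps$ is a power of two, the group $\Lambda\times(\ZZ/n\ZZ)^d$ is isomorphic to a cubic torus. So the inequality applies to our model with $V=0$. Multiplying it by $\omega N$ gives, for finite $N$,
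\[
M\le h\,\partial_hM+(\omega N)^{-2}M^2\big(M+\av{\phi_0;\mathcal E}\big).
\]
As $N\to\infty$ we have $\omega N\to\infty$, so only the first term of $\mathcal E$ contributes. By \eqref{eq:omega} the limit is
\[
M\le h\,\partial_hM-3\lambda M^2\,\partial_\mu M .
\]
In terms of $\Theta=H/v$ this says $\partial_v\Theta\le3\lambda v\,\partial_\mu\Theta$. Hence $v\mapsto\Theta(\mu_0-\frac32\lambda v^2,v)$ is non-increasing for every $\mu_0$, and
\[
\Theta(\mu,v)\le\Theta(\mu+\tfrac32\lambda v^2,0+).
\]
It remains to use $\Theta(\cdot,0+)=1/\chi$ and $0\le\partial_\mu\Theta\le1$.
\end{proof}

The next two lemmas use random currents \cite{Aiz82}, with the field represented by edges to a ghost vertex. A current $\mathbf n$ assigns a non-negative integer to each edge and has weight $\prod_eJ_e^{\mathbf n_e}/\mathbf n_e!$. Its sources $\partial\mathbf n$ are the non-ghost vertices of odd degree. The weight of a set of pairs $(\mathbf n_1,\mathbf n_2)$ is always divided by the total weight of all sourceless pairs. Thus the pairs with sources $(I,I')$ have weight $\av{\sigma_I}\av{\sigma_{I'}}$.

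We use the switching lemma \cite[Lemma 2.2]{ADS15}. It states that the weight of the pairs with sources $(I\triangle\{i,j\},\{i,j\})$ equals that of the pairs with sources $(I,\emptyset)$ in which $i$ and $j$ are connected by $\mathbf n_1+\mathbf n_2$. The connection must lie in the graph carrying $\mathbf n_2$, which may be a subgraph of the one carrying $\mathbf n_1$. A subscript $A^c$ refers to the model with the spins in $A$ deleted.

\begin{lemma}\label{lem:cluster}
There is a measure $\mathsf P$ on potentials $W\ge0$, of total mass $M$, such that for all $x$,
\[
\int M^W(x)\,\mathsf P(\dd W)=D(x),\qquad\int W(x)M^W(x)\,\mathsf P(\dd W)\le3\lambda\,G(x)D(0).
\]
\end{lemma}

\begin{proof}
Let $\mathbf n_1$ have field $h$ and $\mathbf n_2$ field $0$, so that connections and clusters do not use the ghost. For a spin $o$, let $\pi_o(A)$ be the weight of the pairs with sources $(\{o\},\emptyset)$ in which the cluster of $o$ is $A$. Then $\sum_A\pi_o(A)=\av{\sigma_o}_h$, and switching gives
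\begin{equation}\label{eq:c1}
\sum_{A\ni i}\pi_o(A)=\av{\sigma_o\sigma_i}_0\av{\sigma_i}_h .
\end{equation}
Again by switching, $\Delta_{oj}:=\av{\sigma_o\sigma_j}_h-\av{\sigma_o\sigma_j}_0$ is the weight of the pairs with sources $(\{o,j\},\emptyset)$ in which $o$ and $j$ are not connected. Summing first over the currents outside the cluster of $o$ gives
\begin{equation}\label{eq:c2}
\Delta_{oj}=\sum_A\pi_o(A)\av{\sigma_j}_{A^c,h},
\end{equation}
with the convention that $\av{\sigma_j}_{A^c,h}=0$ for $j\in A$.

Now restrict to those pairs in which $o$ is connected to $i$. Decompose instead according to the cluster $A'$ of $j$, and apply \eqref{eq:c1} outside $A'$. By Griffiths' inequality and \eqref{eq:c2},
\begin{equation}\label{eq:c3}
\sum_{A\ni i}\pi_o(A)\av{\sigma_j}_{A^c,h}=\sum_{A'}\pi_j(A')\av{\sigma_o\sigma_i}_{A'^c,0}\av{\sigma_i}_{A'^c,h}\le\av{\sigma_o\sigma_i}_0\,\Delta_{ji}.
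\end{equation}

Take $o$ at the site $0$. Let $\mathsf P_N$ be the image of $\omega N\pi_o$ under the map $A\mapsto W$ given by \eqref{eq:delete}, where $n_x$ counts the spins of $A$ at $x$. Its mass tends to $M$. Summing \eqref{eq:c1} over the spins $i$ at $x$ and using \eqref{eq:omega}, we get $\int W(x)\,\dd\mathsf P_N\to3\lambda G(x)M$. So $(\mathsf P_N)$ is tight. Let $\mathsf P$ be a limit point.

The function $\omega\sum_{j\text{ at }x}\av{\sigma_j}_{A^c,h}$ depends on $A$ only through $W$. It is bounded uniformly in $N$, and it converges to $M^W(x)$ locally uniformly in $W$. The first claim follows on summing \eqref{eq:c2} over $j$ at $x$ and multiplying by $\omega^2N$. For the second, sum \eqref{eq:c3} over $i,j$ at $x$ and multiply by $(\eps^dN)^{-1}$. The right-hand side tends to $3\lambda G(x)D(0)$ by \eqref{eq:omega}, and Fatou's lemma concludes the proof.
\end{proof}

\begin{lemma}\label{lem:ratio}
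The ratio $\mathcal R(V)=\av{\ee^{-\frac12\int V\phi^2}}_{0,h}\big/\av{\ee^{-\frac12\int V\phi^2}}_{0,0}$ is decreasing in $V\ge0$, and
\[
\log\mathcal R(V)\le-\frac{D(0)}2\int V+\frac{M^2}2\int V\,(G*V).
\]
\end{lemma}

\begin{proof}
Monotonicity follows from $\av{\phi_x^2}_{V,h}\ge\av{\phi_x^2}_{V,0}$. The bound follows from Taylor's formula for $\tau\mapsto\log\mathcal R(\tau V)$ once we show that, for all $V\ge0$,
\begin{equation}\label{eq:energy}
\av{\phi_x^2;\phi_y^2}_{V,h}\le\av{\phi_x^2;\phi_y^2}_{V,0}+4M^2G(x-y).
\end{equation}
Take distinct spins $i,i'$ at $x$ and $j,j'$ at $y$, and let both currents have field $h$. By switching, $\av{\sigma_i\sigma_{i'};\sigma_j\sigma_{j'}}_h$ is the weight of the pairs with sources $(\{i,i',j,j'\},\emptyset)$ in which $j$ and $j'$ are not connected, even through the ghost. A cluster which avoids the ghost contains an even number of sources. There are two cases.

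Suppose that neither $j$ nor $j'$ is connected to the ghost. Then the union $A$ of their clusters contains all four sources. For given $A$, the weight depends on $h$ only through the factor $(Z_{A^c,h}/Z_h)^2$, where $Z$ denotes the partition function. By Griffiths' inequality this factor is largest at $h=0$. So these pairs contribute at most $\av{\sigma_i\sigma_{i'};\sigma_j\sigma_{j'}}_0$.

Otherwise exactly one of them, say $j'$, is connected to the ghost. The cluster $A$ of $j$ then contains exactly one of $i,i'$, say $i$. By switching between $j'$ and the ghost, the sum over the currents outside $A$ produces the factor $\av{\sigma_{i'}}_{A^c,h}\av{\sigma_{j'}}_{A^c,h}\le\av{\sigma_{i'}}_h\av{\sigma_{j'}}_h$. The remaining sum is at most the weight of the pairs with sources $(\{i,j\},\emptyset)$ in which $j$ is not connected to the ghost. This weight is $\av{\sigma_i;\sigma_j}_h\le\av{\sigma_i\sigma_j}_0$. There are four such choices.

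Now sum over the spins and multiply by $\omega^4$. Terms with coinciding spins contribute $O(\omega^2N)\to0$. In the limit we obtain \eqref{eq:energy}, because $M^V\le M$ and $\av{\phi_x\phi_y}_{V,0}\le G(x-y)$.
\end{proof}

\section{Control of the magnetisation in dimension three}

All constants in this appendix depend only on $\lambda$.

\begin{theorem}\label{thm:static}
Let $d=3$. There are $c,C,v_0>0$ such that, for all $\eps$, $L$ and $\mu$ with $\chi(\mu)\le L^2$,
\[
\chi(\mu+s)\le Cs^{-2}\quad(0<s\le1),\qquad H(\mu,v)\ge c\,v^{241}\quad(0<v\le v_0).
\]
\end{theorem}

The first bound is the $\Phi^4$ form of a bound of Aizenman and Graham \cite{AG83}, and Step 2 below follows their idea. The second bound is the main point.

Let $X$ be the random walk generated by $\Delta^\eps$. Its local time $\ell_s$ is defined by $\int F\ell_s=\int_0^sF(X_r)\,\dd r$. For $t\in(0,\infty]$ set
\begin{align*}
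z_h^V(\ell)&=\exp\Big(-\int\big[\lambda\ell^2+(\mu_\eps+V)\ell\big]\Big)\av{\ee^{-\lambda\int\ell\phi^2}}_{V,h},\\
Q_t^VF(x)&=\int_0^t\E_x\big[z_h^V(\ell_s)F(X_s)\big]\,\dd s .
\end{align*}
The representation of Brydges, Fr\"ohlich and Spencer \cite{BFS82} states that $M^V=hQ_\infty^V1$, and that for $h=0$ the kernel of $Q_\infty^V$ is $\av{\phi_x\phi_y}_{V,0}$. The definition gives the identity, and Griffiths' inequalities give the two bounds, in
\begin{equation}\label{eq:z}
z_h^V(\ell+\ell')=z_h^V(\ell)\,z_h^{V+2\lambda\ell}(\ell'),\qquad
\ee^{-\int W\ell}z_h^V(\ell)\le z_h^{V+W}(\ell),\qquad z_h^V\le z_0^V .
\end{equation}

Put $\Gamma_t=\ee\,G_{\mu+1/t}$ for $t<\infty$, and $\Gamma_\infty=G$. For $s\le t<\infty$, \eqref{eq:z} gives $z_h^V(\ell_s)\le z_0^V(\ell_s)\le\ee\,z_0^{V+1/t}(\ell_s)$. Hence, for all $V\ge0$ and $h\ge0$,
\begin{equation}\label{eq:kernel}
Q_t^V(x,y)\le\min\{G(x-y),\Gamma_t(x-y)\}.
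\end{equation}
Splitting the walk at time $s$ gives
\begin{equation}\label{eq:split}
M^V(x)=h\,Q_s^V1(x)+\E_x\big[z_h^V(\ell_s)M^{V+2\lambda\ell_s}(X_s)\big].
\end{equation}

\begin{lemma}\label{lem:res}
For $V,W,F\ge0$ and $t\le\infty$,
\[
Q_t^VF\le Q_t^{V+W}F+\Gamma_t*\big(W\,Q_t^{V+W}F\big).
\]
In particular, $M^V\le M^{V+W}+G*(WM^{V+W})$.
\end{lemma}

\begin{proof}
In the definition of $Q_t^VF$ insert
\[
1=\ee^{-\int W\ell_s}+\int_0^sW(X_r)\,\ee^{-\int W(\ell_s-\ell_r)}\,\dd r .
\]
By \eqref{eq:z}, the first term contributes at most $Q_t^{V+W}F$. For the second, write $\ell'=\ell_s-\ell_r$. Again by \eqref{eq:z},
\[
z_h^V(\ell_s)\,\ee^{-\int W\ell'}\le z_h^{V+2\lambda\ell'}(\ell_r)\,z_h^{V+W}(\ell').
\]
Given $X_r$, the two pieces of the walk are independent. Let both durations range over $[0,t]$. Fix the second piece and integrate out the first using \eqref{eq:kernel}, which is uniform in the potential.
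\end{proof}

The next lemma bounds the energy difference $D(0)$ from below by an average of $D$ over larger distances.

\begin{lemma}\label{lem:harnack}
For $t<\infty$ let $q_t(x)=Q_t^0(0,x)$ and $\mathsf B_t=\int\Gamma_tG$. Then
\[
\int q_tD\le t\,(1+3\lambda\mathsf B_t)^2D(0).
\]
\end{lemma}

\begin{proof}
Fix $W\ge0$. Apply Lemma \ref{lem:res} to the potentials $W$ and $W+2\lambda\ell_s$, and use $M^{W+2\lambda\ell_s}\le M^{W+2\lambda\ell_r}$ for $r\le s$. This gives
\[
M^W(X_s)\le M^{W+2\lambda\ell_s}(X_s)+2\lambda\int_0^sG(X_s-X_r)\,M^{W+2\lambda\ell_r}(X_r)\,\dd r .
\]
Multiply by $z_h^W(\ell_s)$, take expectations and integrate over $s\le t$. In the last term, split the walk at time $r$. By \eqref{eq:z} and \eqref{eq:kernel}, the piece after time $r$ contributes at most $\mathsf B_t$. By \eqref{eq:split} we conclude that
\[
Q_t^WM^W\le t\,(1+2\lambda\mathsf B_t)\,M^W .
\]
Lemma \ref{lem:res}, with $V=0$ and $F=M^W$, now gives
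\[
Q_t^0M^W\le t\,(1+2\lambda\mathsf B_t)\big(M^W+\Gamma_t*(WM^W)\big).
\]
Evaluate this at $0$ and integrate against the measure $\mathsf P$ of Lemma \ref{lem:cluster}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:static}]
\emph{Step 1}: Let $0<r\le L$ and split the Fourier series of $G$ at $|p|=1/r$. By (F1), and since the zero mode contributes $\chi/L^3\le1/r$, there is an even function $g_r\ge0$ with
\begin{equation}\label{eq:fourier}
G\le C/r+g_r,\qquad\|g_r\|_2^2\le Cr .
\end{equation}
If $0\le F\le G$, take $r=(\int F)^{1/2}\le L$. Since $\|F\|_2^2\le\int FG$, we get $\int FG\le Cr+C(r\int FG)^{1/2}$. Therefore
\begin{equation}\label{eq:bubble}
\int FG\le C\Big(\int F\Big)^{1/2}.
\end{equation}

\emph{Step 2}: By Lemmas \ref{lem:cluster} and \ref{lem:res},
\[
M^2-D(0)=\int\big(M-M^W(0)\big)\,\mathsf P(\dd W)\le3\lambda D(0)\int G^2 .
\]
As $h\to0$ we have $M/h\to\chi$ and $D(0)/h^2\to-\partial_\mu\chi$. With \eqref{eq:bubble}, this gives $(1+C\chi^{1/2})\,\partial_\mu\chi^{-1}\ge1$. The inequality holds at all masses above $\mu$, because $\chi$ is decreasing. Integrating it, we find
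\[
\chi(\mu+s)^{-1}+2C\chi(\mu+s)^{-1/2}\ge s,
\]
which is the first claim. By \eqref{eq:bubble} it follows that, for $t\ge1$,
\begin{equation}\label{eq:gamma}
\|\Gamma_t\|_1\le Ct^2,\qquad\|\Gamma_t\|_2^2\le\ee\,\mathsf B_t\le Ct .
\end{equation}

\emph{Step 3}: Choose $h$ such that $M=v\le v_0$, and set $t=v^{-120}$. Suppose, for a contradiction, that
\begin{equation}\label{eq:contra}
h\,\|\Gamma_t\|_1\le v/2 .
\end{equation}
Then \eqref{eq:split}, \eqref{eq:kernel} and $M^V\le v$ show that
\begin{equation}\label{eq:survive}
\E_0z_h^0(\ell_s)\ge\tfrac12\qquad\text{for all }s\le t .
\end{equation}
In particular, $t/2\le\chi\le L^2$.

Let $\tau=C_1v^{-4}$, where $C_1$ is a large constant, and take $v_0$ so small that $\tau\le t$. Then $K:=\int q_\tau\ge\tau/2$. Using $D\ge v^2-G$, $q_\tau\le G$ and \eqref{eq:bubble}, we get
\[
\int q_\tau D\ge v^2K-C\sqrt K\ge v^2\tau/4 .
\]
Lemma \ref{lem:harnack} and \eqref{eq:gamma} therefore give
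\begin{equation}\label{eq:D}
D(0)\ge cv^2\tau^{-2}\ge cv^{10}.
\end{equation}

\emph{Step 4}: We show that the local time of most walks has small energy. Take $r=t^{1/6}\le L$ in \eqref{eq:fourier} and put
\[
Y_s=\int_{0<a<b<s}g_r(X_b-X_a)\,\dd a\,\dd b .
\]
For $s\le t$ we then have $\int\ell_s\,(G*\ell_s)\le Ct^{11/6}+2Y_s$. H\"older's inequality in $a$ gives
\[
Y_s^{12}\le12!\,t^{11}\int_{0<a<b_1<\dots<b_{12}<s}\ \prod_{i=1}^{12}g_r(X_{b_i}-X_a)\,\dd a\,\dd b_1\cdots\dd b_{12}.
\]
Multiply by $z_h^0(\ell_s)$ and split the walk at the times $a,b_1,\dots,b_{12}$ using \eqref{eq:z}. Integrate out the pieces from last to first using \eqref{eq:kernel}. The first and the last piece each give a factor $\|\Gamma_t\|_1$. Each of the other twelve gives at most $\|\Gamma_t\|_2\|g_r\|_2\le Ct^{7/12}$. Thus
\[
\int_0^t\E_0\big[z_h^0(\ell_s)Y_s^{12}\big]\,\dd s\le Ct^{11}\,t^4\,t^7=Ct^{22},
\]
and by Markov's inequality
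\begin{equation}\label{eq:bad}
\int_0^t\E_0\big[z_h^0(\ell_s)\,\mathbf 1_{\{Y_s>t^{11/6}\}}\big]\,\dd s\le C .
\end{equation}

\emph{Step 5}: By definition, $z_h^0(\ell)=z_0^0(\ell)\,\mathcal R(2\lambda\ell)$. Let $s\in[t/2,t]$ and suppose that $Y_s\le t^{11/6}$. For $0<\delta\le\lambda$, Lemma \ref{lem:ratio} and \eqref{eq:D} give
\[
\log\mathcal R(2\lambda\ell_s)\le\log\mathcal R(2\delta\ell_s)\le-c\,\delta v^{10}t+C\delta^2v^2t^{11/6}.
\]
Choose $\delta=c_1v^8t^{-1/6}$ with $c_1$ small. The right-hand side is then at most $-cv^{18}t^{1/6}=-cv^{-2}$. Combining this with \eqref{eq:survive}, \eqref{eq:bad} and \eqref{eq:kernel} for $h=0$, we obtain
\[
\frac t4\le\int_{t/2}^t\E_0z_h^0(\ell_s)\,\dd s\le C+\|\Gamma_t\|_1\,\ee^{-c/v^2}\le C+Ct^2\ee^{-c/v^2}.
\]
Since $t=v^{-120}$, this is impossible when $v_0$ is small. So \eqref{eq:contra} fails, and $h\ge cv\,t^{-2}=cv^{241}$.
\end{proof}

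\end{document}
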